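# Deninger's trace formula for foliated flows: a counterexample, the corrected formula, and regularized determinants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deninger conjectured a Lefschetz trace formula on reduced leafwise cohomology for codimension-one foliated flows with fixed points. We show that the conjecture is false as stated, for any trace determined by the action on cohomology. We then prove a corrected formula for all nondegenerate, transversely simple flows on transversely oriented foliations, in every dimension. It uses a single canonical reduced leafwise cohomology, and the trace in each degree is the sum of the eigenvalues. We also express the completed zeta function as a graded regularized determinant. In dimension three the individual determinants exist and are entire. This proves Deninger's determinant formula with Gamma factors and without any isometry assumption.

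## 1. Introduction

### 1.1 The problem

Let $M$ be a closed manifold with a transversely oriented foliation $\mathcal F$ of codimension one. Let $\phi^t$ be a smooth flow that maps leaves to leaves, with generator $Z$.

As in [AKL3], we assume throughout that $\phi$ is *transversely simple*: the image $\bar Z$ of $Z$ in $TM/T\mathcal F$ is transverse to the zero section. Its zero set $M^0$ is then a finite union of compact leaves, the *preserved leaves*. On a transversal to a preserved leaf $L$, the flow induces $x\mapsto e^{\kappa_Lt}x$ in a suitable coordinate, with $\kappa_L\ne0$. We call $L$ *attracting* if $\kappa_L<0$ and *repelling* if $\kappa_L>0$.

The flow is *nondegenerate* if:

- at each fixed point, $1$ is not an eigenvalue of $D\phi^t$ for any $t>0$;
- for each closed orbit $\gamma$, of least period $\ell(\gamma)$, and each $k\ge1$,
$$\epsilon_\gamma(k):=\operatorname{sgn}\det\big(1-D\phi^{k\ell(\gamma)}\mid T_pM/\mathbb RZ\big)\neq0\qquad(p\in\gamma).$$

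Let $\bar H^n(\mathcal F)=\ker d_{\mathcal F}/\overline{\operatorname{im}d_{\mathcal F}}$ be the reduced cohomology of smooth complex leafwise forms. As a model for the explicit formulas of number theory, Deninger [D1], [D2, Conjecture 3.1] conjectured that for nondegenerate flows there is a natural trace such that, in $\mathcal D'(\mathbb R_{>0})$,
$$\sum_n(-1)^n\operatorname{Tr}(\phi^*\mid\bar H^n(\mathcal F))=\sum_{\gamma\not\subset M^0}\ell(\gamma)\sum_{k\ge1}\epsilon_\gamma(k)\,\delta_{k\ell(\gamma)}+\sum_{L\subset M^0}\frac{\chi(L)}{|1-e^{\kappa_Lt}|}.\tag{1}$$
He writes the last term as a signed sum over fixed points; the two forms agree by Poincaré–Hopf. He also predicted that the dynamical zeta function is an alternating product of regularized determinants, each an entire function [D3, §4].

### 1.2 Previous results

Álvarez López and Kordyukov [AK] proved (1) when $M^0=\emptyset$. Deninger and Singhof [DS] disproved a more general type of trace formula; the codimension-one conjecture in [D2] postdates their example.

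The case $M^0\neq\emptyset$ was the goal of the work of Álvarez López, Kordyukov and Leichtnam [AKL1, AKL2, AKL3]. For even-dimensional leaves, after deforming the flow so that it is the identity on $M^0$, they obtain a trace formula on all of $\mathbb R$. Its left side combines two cohomologies and several renormalizations, including a b-trace for specially chosen metrics. They write that "it seems there is no reasonable definition" of it with a single leafwise reduced cohomology.

The determinant formula was proved in dimension three, with $M^0=\emptyset$, for fibrations and for flows leafwise homotopic to isometric ones, under further assumptions on the closed orbits [AKM]; see also [K].

### 1.3 New results

**Theorem A.** *There are a real-analytic foliation of $T^3$ and two real-analytic, nondegenerate, transversely simple foliated flows, with fixed points on every preserved leaf, that have the following properties. They induce the same operator on $\bar H^\bullet(\mathcal F)$ for every $t$. The right sides of (1) are $0$ and $4\pi\sum_{k\ge1}\delta_{2\pi k}$, respectively.*

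Thus no trace determined by the action on cohomology can satisfy (1). We correct both sides of the formula; §7 shows why the left side must also change.

Let $M^+$ be the union of the repelling leaves. Let $\mathcal A^n$ be the space of distributional sections of $\Lambda^nT^*\mathcal F\otimes\mathbb C$ that are smooth outside $M^+$. Give it the topology of weak convergence on $M$ together with $C^\infty$ convergence on compact subsets of $M\setminus M^+$. Put
$$\mathcal H^n=\bar H^n(\mathcal A,d_{\mathcal F}).$$
No choices are involved, and $\mathcal H^n=\bar H^n(\mathcal F)$ if there are no repelling leaves. Let $\Theta$ be the operator induced by the Lie derivative $\mathcal L_Z$. For $f\in C_c^\infty(\mathbb R_{>0})$, put
$$A_f=\int f(t)\phi^{t*}\,dt,\qquad \hat f(\lambda)=\int f(t)e^{\lambda t}\,dt.$$

We say that an operator $P$ on a topological vector space $X$ *splits* if $X=X_0\oplus X_1$ topologically, with both summands invariant, $P$ nilpotent on $X_0$, and $P$ a topological automorphism of $X_1$. We call $X_0$ the *nilpotent part*.

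**Theorem B.** *For every $\lambda\in\mathbb C$, the operator $\Theta-\lambda$ splits on $\mathcal H^n$, with nilpotent part of finite dimension $m_n(\lambda)$. For $\mu\neq0$, the operator $A_f-\mu$ also splits with finite-dimensional nilpotent part.*

*The nonzero eigenvalues of $A_f$, with algebraic multiplicity, are the nonzero numbers $\hat f(\lambda)$, repeated $m_n(\lambda)$ times. They are absolutely summable, and their sum defines the distribution*
$$\operatorname{Tr}(\phi^*\mid\mathcal H^n)=\sum_\lambda m_n(\lambda)e^{\lambda t}\in\mathcal D'(\mathbb R_{>0}).$$

Section 4 computes all but finitely many of the $m_n(\lambda)$ topologically.

For a closed orbit $c$ inside a preserved leaf $L$, let $\nu_c>0$ be the multiplier of $D\phi^{\ell(c)}$ on $TM/T\mathcal F$, and put
$$\ell^*(c)=\ell(c)-\kappa_L^{-1}\log\nu_c .$$
Call $c$ *anomalous* if $\ell^*(c)>\ell(c)$. This means that $c$ is transversely attracting in a repelling leaf, or transversely repelling in an attracting leaf.

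**Theorem C.** *If $\phi$ is nondegenerate, then in $\mathcal D'(\mathbb R_{>0})$,*
$$\begin{aligned}\sum_n(-1)^n\operatorname{Tr}(\phi^*\mid\mathcal H^n)={}&\sum_{\gamma\not\subset M^0}\ell(\gamma)\sum_{k\ge1}\epsilon_\gamma(k)\,\delta_{k\ell(\gamma)}+\sum_{L\subset M^0}\frac{\chi(L)}{|1-e^{\kappa_Lt}|}\\&+2\sum_{c\ \mathrm{anomalous}}\ell^*(c)\sum_{k\ge1}\epsilon_c(k)\,\delta_{k\ell^*(c)}.\end{aligned}\tag{2}$$

In particular, Deninger's right side is correct for $\mathcal H^\bullet$ whenever no closed orbit lies in a leaf.

Write the sum of the Dirac terms in (2) as $\sum_tN_t\delta_t$, and define
$$\zeta(s)=\exp\sum_t\frac{N_t}{t}e^{-st}.$$
If there are no anomalous orbits and $\epsilon_\gamma(k)=\epsilon_\gamma$ for all $k$, this is the expansion of the Euler product $\prod_{\gamma\not\subset M^0}(1-e^{-s\ell(\gamma)})^{-\epsilon_\gamma}$. Put $s_L=s/|\kappa_L|$ for attracting $L$ and $s_L=1+s/\kappa_L$ for repelling $L$. Define
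$$\hat\zeta(s)=\zeta(s)\prod_{L\subset M^0}\left(\frac{|\kappa_L|^{s_L-1/2}\,\Gamma(s_L)}{\sqrt{2\pi}}\right)^{\chi(L)}.$$
For $\operatorname{Re}s\gg0$ and $\operatorname{Re}u>1$, let $\xi_n(s,u)=\sum_\lambda m_n(\lambda)(s-\lambda)^{-u}$. When this continues meromorphically in $u$ and is regular at $0$, set
$$\det\nolimits_\infty(s-\Theta\mid\mathcal H^n)=\exp(-\partial_u\xi_n(s,0)).$$
By an *exponential polynomial* we mean a finite sum $\sum c_je^{a_js}$ with $c_j\in\mathbb C$ and $a_j\in\mathbb R$.

**Theorem D.** *Let $\phi$ be nondegenerate.*

(a) *The series defining $\zeta$ converges for $\operatorname{Re}s\gg0$, and $\zeta$ is a quotient of exponential polynomials. The function $\xi=\sum_n(-1)^n\xi_n$ continues meromorphically in $u$, is regular at $0$, and satisfies $\hat\zeta(s)=\exp\partial_u\xi(s,0)$.*

(b) *If $\dim M\le3$, each regularized determinant exists and extends to an entire function with divisor $m_n$, and*
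$$\hat\zeta(s)=\prod_n\det\nolimits_\infty(s-\Theta\mid\mathcal H^n)^{(-1)^{n+1}}.$$

Dimension three is the case corresponding to number fields in Deninger's dictionary. In higher dimensions we obtain (b) only under an additional hypothesis, stated at the end of §6.

**Sources of the method.** The use of forms that are smooth at attractors and singular at repellers comes from the theory of Ruelle resonances [FS, DR]. Averaging a leafwise smoothing operator along the flow is the device of [AK, AKL1]; we use de Rham's regularization in place of the heat operator. The local trace computation is Guillemin's [G]. The relation between orbit zeta functions and torsion is due to Fried [F].

## 2. Invariance and the counterexample

**Lemma 1.** *Two foliated flows with the same $\bar Z$ induce the same operators $\phi^{t*}$, $A_f$ and $\Theta$ on $\bar H^\bullet(\mathcal F)$ and on $\mathcal H^\bullet$.*

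*Proof.* The set $M^+$ depends only on $\bar Z$. The difference $V=Z_1-Z_2$ is tangent to $\mathcal F$, so $\mathcal L_V=[d_{\mathcal F},\iota_V]$, where the bracket is graded. Hence
$$\phi_1^{t*}-\phi_2^{t*}=\Big[d_{\mathcal F},\int_0^t\phi_1^{r*}\iota_V\phi_2^{(t-r)*}\,dr\Big].$$
Integrating against $f$ gives the statement for $A_f$. ∎

*Proof of Theorem A.* Use coordinates $(\theta,u,v)$ on $(\mathbb R/2\pi\mathbb Z)^3$, and let $\mathcal F=\ker(d\theta+\sin\theta\,du)$. Put
$$g=\frac{1+\cos v}{2}+\frac{1-\cos v}{2}\sin u,\qquad V=g\,(\partial_u-\sin\theta\,\partial_\theta)-\sin v\,\partial_v .$$
The field $V$ is tangent to $\mathcal F$, and $\sin\theta\,\partial_\theta$ preserves $\mathcal F$. Consider $Z=\sin\theta\,\partial_\theta+b(\theta)V$, with
$$b=\tfrac12\qquad\text{or}\qquad b=1-\tfrac12\cos\theta .$$
Both flows are transversely simple, with preserved leaves $\theta=0$ and $\theta=\pi$. By Lemma 1 they act identically on cohomology. Their equations are
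$$\dot\theta=(1-bg)\sin\theta,\qquad \dot u=bg,\qquad \dot v=-b\sin v .$$
Since $b>0$, compact orbits lie in $\{v=0\}\cup\{v=\pi\}$.

On $v=\pi$ we have $\dot u=b\sin u$. A compact orbit there must have $\sin u=0$, and then $\sin\theta=0$. This gives four hyperbolic fixed points, two on each preserved torus. Their contributions to (1) cancel.

On $v=0$ we have $\dot u=b$ and $\dot\theta=(1-b)\sin\theta$. For $b=\frac12$, the closed orbits are two hyperbolic orbits in the preserved leaves. For the other choice, $\dot\theta=\frac12\sin\theta\cos\theta$. Besides two hyperbolic orbits in the preserved leaves, there are now two attracting orbits $\theta=\pm\pi/2$. Each has period $2\pi$ and $\epsilon(k)=1$ for all $k$. ∎

For the second flow, the orbit in $\theta=\pi$ is anomalous, with $\ell=4\pi/3$, $\ell^*=2\pi$ and $\epsilon(k)=-1$. So the right side of (2) vanishes for both flows.

## 3. The spectrum

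### 3.1 Normal form and filtration

The following normal form is contained in [AKL2]. We include a proof.

**Lemma 2.** *Each preserved leaf $L$ has a neighbourhood $L\times(-2,2)$ on which $\mathcal F=\ker(dx+x\eta)$, with $\eta$ a closed form on $L$, and $Z-\kappa_Lx\partial_x$ is tangent to $\mathcal F$.*

*Proof.* Choose a tubular neighbourhood with fibres transverse to $\mathcal F$. Let $Y=g\,x\partial_x$ be the field along the fibres with $\bar Y=\bar Z$. It preserves $\mathcal F$ and is invariant under holonomy between nearby fibres. Thus $g|_L$ is a nonzero constant $\kappa_L$.

Replacing $x$ by $x\exp\int_0^x(\kappa_L/g-1)\,dr/r$ makes $Y=\kappa_Lx\partial_x$. Write $\mathcal F=\ker(dx+\eta_x)$. Invariance under $Y$ gives $\eta_x=x\eta$, and integrability gives $d\eta=0$. Finally, rescale $x$. ∎

Call the flow *normalized* if $Z=\kappa_Lx\partial_x$ on these neighbourhoods, which we take to be disjoint. By Lemma 1, after a cutoff and a rescaling of $x$, we may assume this when studying cohomology. We do so until §5.2.

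Near $L$, identify $T\mathcal F$ with $TL$ by projection. Leafwise forms become forms on $L$ depending on $x$, and
$$d_{\mathcal F}=d_L-\eta\wedge x\partial_x,\qquad \Theta=\kappa_Lx\partial_x,\qquad(\phi^{t*}\alpha)(x)=\alpha(e^{\kappa_Lt}x).\tag{3}$$

Let $U_\pm$ be the union of the sets $L\times[-1,1]$ with $\pm\kappa_L>0$. Put
$$W=M\setminus\operatorname{int}(U_+\cup U_-),\qquad \partial_\pm W=\partial U_\pm .$$
Orbits enter $W$ through $\partial_+W$ and leave through $\partial_-W$. An orbit that leaves never returns.

Let $C_+\subset\mathcal A$ consist of the elements supported in $U_+$, and let $\mathcal B\subset\mathcal A$ consist of those vanishing on $U_-$. The filtration
$$C_+\subset\mathcal B\subset\mathcal A$$
is preserved by $d_{\mathcal F}$, by $\Theta$, and by $\phi^{t*}$ for $t\ge0$. Its quotients are:

- $C=\mathcal B/C_+$, the smooth leafwise forms on $W$ that vanish to infinite order at $\partial_-W$;
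- $C_-=\mathcal A/\mathcal B$, the smooth leafwise forms on $U_-$.

By Seeley's extension theorem [S], both quotient maps have continuous linear sections.

### 3.2 A regularization of $A_f$

Fix $f$ with support in $(2t_0,t_1)$, where $t_0>0$. The set $K=\phi^{t_0}(W)\cap\phi^{-t_0}(W)$ is a compact subset of $\operatorname{int}W$. Choose vector fields $V_1,\dots,V_r$ tangent to $\mathcal F$, supported in $\operatorname{int}W$, and spanning $T\mathcal F$ near $K$.

For $v\in\mathbb R^r$, let $g_v$ be the time-one map of $\sum v_iV_i$. Take $\psi\in C_c^\infty(\mathbb R^r)$, supported near $0$, with $\int\psi=1$. Define
$$\Phi_{t,v}=\phi^{t-t_0}\circ g_v\circ\phi^{t_0},\qquad S=\iint f(t)\psi(v)\,\Phi_{t,v}^*\,dt\,dv .$$
The operator $S$ is a continuous cochain map of $\mathcal A$ preserving the filtration. It equals $A_f$ on $C_\pm$. Cartan's formula for $g_v^*-1$ gives a filtration-preserving homotopy between $S$ and $A_f$. Hence they agree on the cohomology of each complex introduced above.

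**Lemma 3.** *If $\operatorname{supp}\psi$ is small enough, then $S$ acts on $C$ by a smooth kernel on $W\times W$. It extends to a continuous map $L^2(W;\Lambda T^*\mathcal F)\to C$.*

*Proof.* Suppose that $p$ and $\Phi_{t,v}(p)$ both lie in $W$. For $v=0$ this implies $\phi^{t_0}(p)\in K$. By compactness, $\phi^{t_0}(p)$ is close to $K$ for small $v$. The $v$-derivatives of $\Phi_{t,v}(p)$ then span $T\mathcal F$, and its $t$-derivative is transverse to $\mathcal F$.

So $(p,t,v)\mapsto(p,\Phi_{t,v}(p))$ is a submersion over a neighbourhood of $W\times W$. The kernel of $S$ is obtained there by fibre integration, and is smooth. For $p\in W$, the point $\Phi_{t,v}(p)$ lies in $W\cup U_-$, so this kernel describes the action on $C$. It vanishes for $p$ near $\partial_-W$, since then $\phi^{t_0}(p)\in\operatorname{int}U_-$. ∎

### 3.3 Splitting on cochains

If $P$ splits, then $X_0=\ker P^k$ and $X_1=\operatorname{im}P^k$ for large $k$. Every linear map commuting with $P$ therefore preserves both summands.

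**Lemma 4.** *Let $Y\subset X$ be a $P$-invariant, topologically complemented subspace. If $P$ splits on $Y$ and on $Q=X/Y$, then it splits on $X$. Moreover, $0\to Y_0\to X_0\to Q_0\to0$ is exact and has a continuous linear section.*

*Proof.* Write $X=Y\oplus Q$ and $P=\left(\begin{smallmatrix}P_Y&B\\0&P_Q\end{smallmatrix}\right)$. Conjugation by $\left(\begin{smallmatrix}1&R\\0&1\end{smallmatrix}\right)$ adds $RP_Q-P_YR$ to $B$.

On continuous maps $Q_0\to Y_1$, and on continuous maps $Q_1\to Y_0$, the operation $R\mapsto RP_Q-P_YR$ is a sum of commuting invertible and nilpotent operations. It is therefore bijective, and we can remove these two blocks of $B$. Then $P$ is nilpotent on $Y_0\oplus Q_0$ and is a topological automorphism of $Y_1\oplus Q_1$. ∎

Put $I_L=\{0,1,2,\dots\}$ for attracting $L$, and $I_L=\{-1,-2,\dots\}$ for repelling $L$. Write $\Omega(L)$ and $\mathcal D'(L)$ for the smooth and distributional forms on $L$.

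**Proposition 5.** *For $\mu\ne0$, the operator $S-\mu$ splits on $C_+$, $C$, $C_-$, $\mathcal B$ and $\mathcal A$. In each case the nilpotent part is a subcomplex with finite-dimensional Hausdorff cohomology.*

*Proof.* *The complex $C$.* By Lemma 3, $S$ is compact on $L^2$. So $S-\mu$ splits there, with finite-dimensional nilpotent part. That part lies in the image of $S$, hence in $C$. On the complementary part,
$$(S-\mu)^{-1}=\mu^{-1}\big(S(S-\mu)^{-1}-1\big).$$
This inverse preserves $C$ and is continuous in its topology.

*The complex $C_-$.* Work near one attracting leaf, with $\kappa=\kappa_L$. Taylor's formula gives a decomposition into invariant subcomplexes
$$\bigoplus_{k<N}x^k\Omega(L)\ \oplus\ x^NC_- .$$
On $x^k\Omega(L)$, the operator $S$ is the scalar $\hat f(k\kappa)$. On the last summand, after division by $x^N$, it is
$$\alpha\longmapsto\int f(t)e^{N\kappa t}\alpha(e^{\kappa t}x)\,dt .$$
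Its norm in every $C^m$ is at most $\int|f(t)|e^{N\kappa t}dt$, which is less than $|\mu|$ for large $N$. A Neumann series then inverts $S-\mu$.

*The complex $C_+$.* Work near one repelling leaf. Distributional forms supported in $L\times[-1,1]$ are dual to smooth test sections on that set. The transpose of $\phi^{t*}$ is $\varphi\mapsto e^{-\kappa t}\varphi(e^{-\kappa t}x)$, so the preceding argument applies to the test sections. Transposition gives a decomposition into invariant subcomplexes
$$\bigoplus_{k<N}\delta^{(k)}(x)\,\mathcal D'(L)\ \oplus\ X_N,$$
where $X_N$ annihilates the test sections that are polynomial in $x$ of degree less than $N$.

On the $k$-th summand, $S$ is the scalar $\hat f(-(k+1)\kappa)$. On $X_N$, for large $N$, the Neumann series converges to a weakly continuous inverse of $S-\mu$. Its $j$-th term is supported in $|x|\le e^{-2j\kappa t_0}$. The series is therefore finite on compact subsets of $\{x\neq0\}$. So the inverse preserves smoothness there and is continuous on $X_N$.

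*The complexes $\mathcal B$ and $\mathcal A$.* Lemma 4 gives the splitting. As a topological graded space, the nilpotent part $E$ is a direct sum of at most three complexes, and its differential is triangular. Each diagonal complex is finite-dimensional or, by (3), is a finite sum of twisted de Rham complexes on closed manifolds.

Hodge theory supplies on each diagonal complex a continuous operator $h$ such that $1-[d,h]$ has finite rank. Take the direct sum of these operators. Then $\pi=1-[d_{\mathcal F},h]$ is triangular with finite-rank diagonal blocks. Thus $\pi^3$ has finite rank and induces the identity on $H(E)$, so $H(E)$ is finite-dimensional.

A cocycle $\alpha\in E$ is exact precisely when $\pi^3\alpha$ lies in the finite-dimensional space $\pi^3E\cap d_{\mathcal F}E$. This is a closed condition, so $H(E)$ is Hausdorff. The same argument covers $C_\pm$. ∎

### 3.4 Passing to cohomology

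Write $\mathcal A=E\oplus E'$ for the splitting of $S-\mu$. Then
$$H^n(\mathcal A)=H^n(E)\oplus H^n(E'),\qquad \mathcal H^n=H^n(E)\oplus\bar H^n(E').$$
These are splittings of $A_f-\mu$ with the same finite-dimensional nilpotent part. Since $\Theta$ commutes with $A_f$, it preserves them. Furthermore,
$$A_f-\hat f(\lambda)=(\Theta-\lambda)Q_\lambda,\qquad Q_\lambda=\int f(t)\int_0^te^{\lambda(t-r)}\phi^{r*}\,dr\,dt .\tag{4}$$
Here $Q_\lambda$ is a continuous cochain map that preserves the filtration and commutes with $\Theta$ and $A_f$.

Given $\lambda$, choose $f$ with $\mu=\hat f(\lambda)\neq0$. By (4), $\Theta-\lambda$ is a topological automorphism of the second summands above. Hence it splits on both cohomologies, with the same finite-dimensional nilpotent part. We denote such generalized eigenspaces by a subscript $\lambda$.

For any $f$, identity (4) shows that $A_f-\hat f(\lambda)$ is nilpotent on $\mathcal H^n_\lambda$. Decomposing the finite-dimensional space $H^n(E)$ under $\Theta$ gives, for any $f$ and any $\mu\ne0$,
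$$H^n(E)=\bigoplus_{\hat f(\lambda)=\mu}\mathcal H^n_\lambda .\tag{5}$$
This proves Theorem B, except for the summability and the assertion that the trace is a distribution.

The same argument applies to the unreduced cohomologies of $C_\pm$, $C$ and $\mathcal B$. In particular, the long exact sequences of the filtration remain exact on generalized eigenspaces. Put
$$e_n(\lambda)=\dim H^n(C)_\lambda,\qquad \beta_n(\lambda)=\dim H^n(C_+\oplus C_-)_\lambda .$$
The operator $x\partial_x$ acts by $k$ on $x^k$ and by $-k-1$ on $\delta^{(k)}$. So (3) and the proof of Proposition 5 give
$$\beta_n(\lambda)=\sum_L\ \sum_{z\in I_L,\ z\kappa_L=\lambda}\dim H^n(L,d-z\eta).\tag{6}$$
The long exact sequences give
$$m_n\le e_n+\beta_n,\qquad \sum_n(-1)^nm_n=\sum_n(-1)^n(e_n+\beta_n).\tag{7}$$

## 4. The multiplicities

We use a classical fact [L]. The zeros of a nonzero exponential polynomial lie in a vertical strip, and their number in a horizontal band of height one is uniformly bounded, counting multiplicities.

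On $M\setminus M^0$, let $\omega$ be the form with $\ker\omega=T\mathcal F$ and $\omega(Z)=1$. It is closed, because $\iota_Zd\omega=\mathcal L_Z\omega=0$ and $d\omega$ vanishes on $T\mathcal F$.

Triangulate $W$. Let $\mathsf K(s)$ be the cochain complex of $(W,\partial_-W)$ with coefficients in the local system defined by $d-s\omega$. The entries of its coboundary matrices $\partial_n(s)$ are exponential polynomials whose frequencies are periods of $\omega$. Let $r_n$ be the generic rank of $\partial_n(s)$.

**Proposition 6.** *The complex $\mathsf K(s)$ is acyclic for generic $s$. The number $e_n(\lambda)$ is the least order of vanishing at $\lambda$ of an $r_n\times r_n$ minor of $\partial_n(s)$. There are exponential polynomials $p,q$, of the form $1+\sum c_je^{-a_js}$ with $a_j>0$, such that*
$$\sum_n(-1)^ne_n=\operatorname{div}p-\operatorname{div}q .\tag{8}$$

*Proof.* Identify leafwise forms on $W$ with forms killed by $\iota_Z$. Then $C\oplus\omega\wedge C$ is the space of all forms vanishing to infinite order at $\partial_-W$, and
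$$(d-s\omega)(\alpha+\omega\wedge\alpha')=d_{\mathcal F}\alpha+\omega\wedge\big((\Theta-s)\alpha-d_{\mathcal F}\alpha'\big).$$
Take coefficients in $R_k=\mathbb C[s]/(s-\lambda)^k$. By de Rham's theorem, this complex computes the twisted cohomology $H^\bullet(W,\partial_-W;R_k)$. By the displayed formula, it is also the shifted mapping cone of $\Theta-s$ on $C\otimes R_k$.

The operator $\Theta-s$ is invertible on the invariant complement of $H^n(C)_\lambda\otimes R_k$. On that subspace, its cokernel is $H^n(C)_\lambda/(\Theta-\lambda)^kH^n(C)_\lambda$, and its kernel has the same dimension. Thus, for all large $k$,
$$\dim H^n(W,\partial_-W;R_k)=e_n(\lambda)+e_{n-1}(\lambda).\tag{9}$$

Let $\mathcal O$ be the discrete valuation ring of holomorphic germs at $\lambda$. Over $\mathcal O$, the complex $\mathsf K$ is a direct sum of shifts of $\mathcal O$ and of complexes $\mathcal O\xrightarrow{(s-\lambda)^j}\mathcal O$. Summands of the first kind are excluded, because (9) is bounded in $k$. This proves generic acyclicity.

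A summand of the second kind in degrees $n,n+1$ contributes $j$ to the left side of (9) in both degrees. By induction on $n$, the sum of these exponents $j$ is $e_n(\lambda)$. That sum is also the least order of an $r_n\times r_n$ minor.

Finally, the torsion of $\mathsf K$ is an alternating product $\tau=\prod_np_n^{(-1)^n}$ of suitable nonzero minors $p_n$ of $\partial_n$ [T, §§1–2]. A change of bases over $\mathcal O$ multiplies $\tau$ by a unit. The decomposition above therefore gives $\operatorname{ord}_\lambda\tau=\sum(-1)^ne_n(\lambda)$. Multiplying the numerator and denominator of $\tau$ by functions $ce^{as}$ gives $p$ and $q$. ∎

*End of the proof of Theorem B.* By Proposition 6, $e_n$ is bounded by the divisor of an exponential polynomial. By (6), $\beta_n$ is bounded and is supported on finitely many arithmetic progressions tending to $-\infty$.

The function $\hat f$ decays rapidly in vertical strips and exponentially along the negative axis. For fixed support, the bounds are controlled by $C^m$ norms of $f$. By (7), the sum $\sum m_n(\lambda)\hat f(\lambda)$ converges absolutely and defines a distribution. ∎

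The next result is needed for the individual determinants.

**Proposition 7.** *For all but finitely many $\lambda$, we have $m_n(\lambda)=e_n(\lambda)+\beta_n(\lambda)$. For each $L$, the number $\dim H^n(L,d-z\eta)$ is constant for all but finitely many real $z$.*

*Proof.* Let $G\subset\mathbb R$ be the period group of $\eta$, and let $\tilde L\to L$ be the corresponding covering. Write $\eta=dh$ on $\tilde L$. The simplicial chains of $\tilde L$ form a finite free complex over $\mathbb C[G]$. By de Rham's theorem, the pairing
$$(\alpha,\sigma)\longmapsto\int_\sigma e^{-zh}\tilde\alpha$$
identifies $H^n(L,d-z\eta)$ with the dual of the homology of this complex specialized at the character $a\mapsto e^{-za}$.

A nonzero minor of a boundary matrix specializes to a nonzero exponential polynomial in $z$, which has finitely many real zeros. Thus, outside a finite set of real $z$, all boundary matrices retain their generic ranks. This proves the second assertion. For these $z$, Cramer's rule also shows that every specialized cycle lifts to a finite cycle of $\tilde L$. Consequently:

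($*$) A twisted cocycle $\alpha$ is exact if $e^{-zh}\tilde\alpha$ has zero integral on every finite cycle of $\tilde L$.

If $\lambda\notin\bigcup_L\kappa_LI_L$, all $\beta_n(\lambda)$ vanish, and the first assertion follows from the long exact sequences. For all but finitely many of the remaining $\lambda$, all $e_n(\lambda)$ vanish. It then suffices to prove that $H^n(C_+)_\lambda\to H^n(\mathcal A)$ is injective for every $n$, again with finitely many exceptional $\lambda$.

Near a repelling leaf $L$, a class in $H^n(C_+)_\lambda$ is represented by $\alpha\,\delta^{(k)}(x)$. Here $z=-k-1=\lambda/\kappa_L$, and $\alpha$ is a smooth $(d-z\eta)$-cocycle. On the covering, use the coordinate $w=e^hx$, which is constant on leaves. The representative lifts to $e^{-zh}\tilde\alpha\,\delta^{(k)}(w)$.

Suppose it is $d_{\mathcal F}$-exact. Let $O\subset\tilde L$ be a relatively compact open set. Pair a primitive, in the variable $w$, with $w^k$ times a cutoff of sufficiently small support. This shows that $e^{-zh}\tilde\alpha$ is exact on $O$ as a current, hence as a form. Since $O$ is arbitrary, ($*$) shows that $[\alpha]=0$, apart from finitely many $z$. ∎

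## 5. The trace formula

Each complex $(\Omega(L),d-z\eta)$ has Euler characteristic $\chi(L)$. Also, $\sum_{z\in I_L}e^{z\kappa_Lt}=|1-e^{\kappa_Lt}|^{-1}$ for $t>0$. Hence (6) and (7) give
$$\sum_n(-1)^n\operatorname{Tr}(\phi^*\mid\mathcal H^n)=\sum_{n,\lambda}(-1)^ne_n(\lambda)e^{\lambda t}+\sum_L\frac{\chi(L)}{|1-e^{\kappa_Lt}|}.\tag{10}$$
It remains to identify the first term on the right.

### 5.1 Normalized flows

**Proposition 8.** *Suppose that the flow is normalized, and that $\epsilon_\gamma(k)\ne0$ whenever $k\ell(\gamma)\in\operatorname{supp}f$. Then*
$$\sum_{n,\lambda}(-1)^ne_n(\lambda)\hat f(\lambda)=\sum_\gamma\ell(\gamma)\sum_{k\geq1}\epsilon_\gamma(k)f(k\ell(\gamma)).$$

*Proof.* By Lemma 3, $S$ is of trace class on $L^2(W;\Lambda T^*\mathcal F)$. For $\mu\ne0$, its generalized eigenspace $E_\mu$ is a finite-dimensional subcomplex of $C$. Lidskii's theorem and the version of (5) for $C$ give
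$$\operatorname{Str}S=\sum_{\mu\neq0}\mu\sum_n(-1)^n\dim H^n(E_\mu)=\sum_{n,\lambda}(-1)^ne_n(\lambda)\hat f(\lambda).$$
In particular, $\operatorname{Str}S$ does not depend on $\psi$.

We now integrate the kernel over the diagonal. The solutions of $\phi^t(p)=p$ in $W\times\operatorname{supp}f$ lie over $\operatorname{int}W$. By hypothesis, the map $(p,t)\mapsto\phi^t(p)-p$, in local coordinates, is a submersion at these solutions. By compactness, both facts persist for $\Phi_{t,v}$ with $v$ small. Thus
$$J(v)=\iint f(t)\det\big(1-D\Phi_{t,v}\mid T_p\mathcal F\big)\,\delta\big(\Phi_{t,v}(p)-p\big)\,dp\,dt$$
is a well-defined smooth function near $v=0$, and $\operatorname{Str}S=\int\psi(v)J(v)\,dv$. Letting $\psi\to\delta_0$ gives $\operatorname{Str}S=J(0)$.

Near a point of $\gamma$, choose coordinates $(y,z)$ with $Z=\partial_y$, $\omega=dy$ and $\gamma=\{z=0\}$. For $t$ near $k\ell(\gamma)$,
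$$\phi^t(y,z)=\big(y+t-k\ell(\gamma),\,P(z)\big),$$
where $P$ is the $k$-th return map. Integration in $t$ and $z$ leaves
$$f(k\ell(\gamma))\operatorname{sgn}\det(1-DP(0))\,|dy| .$$
Integration around $\gamma$ gives $\ell(\gamma)\epsilon_\gamma(k)f(k\ell(\gamma))$. ∎

### 5.2 Proof of Theorem C

Let $Z$ now generate any nondegenerate flow, and let $\operatorname{supp}f\subset(0,t_1)$. There are finitely many closed orbits of period at most $t_1$. Indeed, periods of a smooth flow on a closed manifold are bounded below, and the implicit function theorem excludes accumulation at a nondegenerate closed orbit or fixed point.

We normalize the flow and determine which closed orbits this creates.

**The deformation.** In the coordinates of Lemma 2, write $Z=\kappa x\partial_x+V$, where $\kappa=\kappa_L$. On either side of $L$, put $y=\log|x|$. Then
$$V=V_x-\eta(V_x)\partial_y,\qquad \omega=\kappa^{-1}(dy+\eta),$$
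for a smooth family of vector fields $V_x$ on $L$. For a closed orbit $c$ of $V_0$, linearizing $\dot x=(\kappa-\eta(V_x))x$ gives
$$\log\nu_c=\kappa\ell(c)-\int_c\eta,\qquad \ell^*(c)=\kappa^{-1}\int_c\eta .$$
Nondegeneracy implies $\nu_c\neq1$, so $\ell^*(c)\ne\ell(c)$.

Choose a smooth function $b$ with $b=0$ on $(-\infty,0]$, $b=1$ on $[1,\infty)$, and $b'>0$ on $(0,1)$. For $j\ge1$, let $Z_j=\kappa x\partial_x+b(y+j)V$ near each preserved leaf, and $Z_j=Z$ elsewhere. Then $\bar Z_j=\bar Z$, and $Z_j$ is normalized after rescaling $x$.

For large $j$, all closed orbits of $Z$ outside $M^0$ with period at most $t_1$ avoid the modified region $\{y<1-j\}$. Any other closed orbit of $Z_j$ with period at most $t_1$ meets that region. It cannot meet $\{y\le-j\}$, because $\dot y=\kappa$ there, whereas $\dot y=0$ at its lowest point. Since $|\dot y|$ is bounded independently of $j$, it lies in $\{0\le y+j\le R\}$ for a constant $R$.

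After translation of $y$ by $j$, the fields $Z_j$ converge in $C^1$ on compact subsets of $L\times\mathbb R$ to
$$Z_\infty=b(y)V_0+\big(\kappa-b(y)\eta(V_0)\big)\partial_y .$$
The limit is the same on both sides of $L$, and it has no zeros.

**Closed orbits of the limit.** A closed orbit of $Z_\infty$ lies in $\{y>0\}$. It cannot project to a zero of $V_0$, over which $\dot y=\kappa$. So it projects to a closed orbit $c$ of $V_0$. Let $u\in\mathbb R/\ell(c)\mathbb Z$ be the time parameter on $c$. Over $c$, the orbits satisfy
$$\frac{dy}{du}=\frac{\kappa}{b(y)}-\eta(\dot c(u)).\tag{11}$$
The return map of this scalar equation is increasing, so all its periodic points are fixed. For a periodic solution, integration of (11) gives
$$\int_0^{\ell(c)}\frac{du}{b(y(u))}=\ell^*(c).$$
The left side is the period for $Z_\infty$, and it is at least $\ell(c)$. Hence $c$ is anomalous, and the solution meets $\{0<y<1\}$. The derivative of the return map at this solution is
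$$\nu'=\exp\Big(-\kappa\int_0^{\ell(c)}\frac{b'(y)}{b(y)^2}\,du\Big).$$
Thus $\log\nu'$ and $\log\nu_c$ both have the sign of $-\kappa$.

Conversely, let $c$ be anomalous. Assume $\kappa>0$; for $\kappa<0$, reverse $u$. The right side of (11) is positive for small $y>0$. So the return map is defined on $(0,\infty)$ and moves small values of $y$ upward. For large $y$, it is translation by $\kappa(\ell(c)-\ell^*(c))<0$. It therefore has a fixed point. All its fixed points have derivative less than $1$, so there is exactly one.

Let $P_c$ be the linearized return map of $c$ within $L$. The linearized return map of the resulting orbit of $Z_\infty$ is block triangular, with diagonal blocks $P_c$ and $\nu'$. That of $c$ in $M$ has diagonal blocks $P_c$ and $\nu_c$. Hence the new orbit is nondegenerate and has signs $\epsilon_c(k)$.

**Conclusion.** Each of the finitely many orbits of $Z_\infty$ with period at most $t_1$ continues to a closed orbit of $Z_j$ for large $j$. The signs of its iterates up to time $t_1$ are unchanged. Its period is exactly $\ell^*(c)$, since the period is the integral of the closed form $\omega$.

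There are no further orbits in this range of periods. Indeed, a sequence of such orbits would subconverge to an iterate of a closed orbit of $Z_\infty$, contradicting the uniqueness in the implicit function theorem.

Thus, for large $j$, the closed orbits of $Z_j$ of period at most $t_1$ are those of $Z$ outside $M^0$, together with two orbits for each anomalous $c$ with $\ell^*(c)\le t_1$, one on each side of its leaf. Apply (10) and Proposition 8 to $Z_j$, and use Lemma 1. This proves (2) on the test function $f$. ∎

## 6. Regularized determinants

The first identity below is the Poisson–Newton formula; see [MP].

**Lemma 9.** *Let $p(s)=1+\sum c_je^{-a_js}$ be an exponential polynomial with all $a_j>0$. For $\operatorname{Re}s\gg0$, expand $-\log p(s)=\sum_{t>0}N_t(p)e^{-st}/t$. Let $\rho$ run over the zeros of $p$, with multiplicity. Then*
$$\sum_\rho e^{\rho t}=\sum_{a>0}N_a(p)\,\delta_a\quad\text{in }\mathcal D'(\mathbb R_{>0}).$$
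*For $\operatorname{Re}s\gg0$, the function $\sum_\rho(s-\rho)^{-u}$ extends to an entire function of $u$, whose derivative at $0$ is $-\log p(s)$.*

*Proof.* The expansion has discrete support and converges absolutely for $\operatorname{Re}s\gg0$. Hadamard factorization gives
$$\sum_\rho(s-\rho)^{-2}=-(p'/p)'(s)=\sum_tN_t(p)\,t\,e^{-st}.\tag{12}$$
For $f\in C_c^\infty(\mathbb R_{>0})$, put $g(t)=f(t)/t$. Integrate (12) against $\hat g(s)\,ds/2\pi i$ on a vertical line far to the right. Both sums converge absolutely and boundedly on that line. Laplace inversion gives $\sum_\rho\hat f(\rho)=\sum_tN_t(p)f(t)$.

For $1<u<2$, the beta integral gives
$$(s-\rho)^{-u}=\frac1{\Gamma(u)\Gamma(2-u)}\int_0^\infty r^{1-u}(s+r-\rho)^{-2}\,dr .$$
Since $\sum_\rho|s+r-\rho|^{-2}=O((1+r)^{-1})$, we may sum over $\rho$ and insert (12). The result is
$$\sum_\rho(s-\rho)^{-u}=\frac1{\Gamma(u)}\sum_tN_t(p)\,t^{u-1}e^{-st}.$$
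The right side is entire in $u$ and has the stated derivative. ∎

*Proof of Theorem D(a).* Take $p,q$ as in (8). Comparing (2) with (10) and using Lemma 9, we get $N_t=N_t(p)-N_t(q)$. So the series for $\zeta$ converges for $\operatorname{Re}s\gg0$, and $\zeta=q/p$.

By (6), (7) and (8),
$$\xi(s,u)=\sum_{p(\rho)=0}(s-\rho)^{-u}-\sum_{q(\rho)=0}(s-\rho)^{-u}+\sum_L\chi(L)\,|\kappa_L|^{-u}\zeta_H(u,s_L),$$
where $\zeta_H$ is the Hurwitz zeta function. Now apply Lemma 9 and Lerch's formulas
$$\zeta_H(0,a)=\tfrac12-a,\qquad \partial_u\zeta_H(0,a)=\log\big(\Gamma(a)/\sqrt{2\pi}\big).\qquad∎$$

*Proof of Theorem D(b).* Call a divisor on $\mathbb C$ *admissible* if it is a finite integer combination of points, progressions $\kappa_LI_L$, and divisors of exponential polynomials. By Lemma 9 and Lerch's formulas, the regularized product over an admissible divisor exists and extends to a meromorphic function with that divisor.

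It suffices to show that each $e_n$ is admissible. Proposition 7 then shows that $m_n$ is admissible. Its determinant is entire because $m_n\ge0$, and the product formula follows from (a).

Let $d=\dim\mathcal F$. By (9), for large $k$,
$$e_0(\lambda)=\dim H^0(W,\partial_-W;R_k),\qquad e_d(\lambda)=\dim H^{d+1}(W,\partial_-W;R_k).$$
Compute the second group by Poincaré–Lefschetz duality. A component $W'$ of $W$ contributes zero to $e_0$ if it meets $\partial_-W$, and zero to $e_d$ if it meets $\partial_+W$. Otherwise, its contribution is the least order at $\lambda$ of the functions
$$\exp\Big(s\int_\sigma\omega\Big)-o(\sigma),\qquad \sigma\in\pi_1(W').$$
Here $o=1$ for $e_0$, and $o$ is the orientation character for $e_d$.

These functions do not all vanish identically, since (9) is bounded in $k$. Their common zeros are simple. If there are any, they form a coset of a discrete subgroup of $i\mathbb R$. Such a coset is a point or the divisor of some $1-ce^{-as}$. Hence $e_0$ and $e_d$ are admissible.

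If $d\le2$, at most $e_1$ remains, and it is admissible by (8). ∎

**Higher dimensions.** Let $G$ be the group generated by the periods of $\omega$. The conclusion of Theorem D(b) holds in any dimension if $\operatorname{rank}G\le2$. It holds for every $G$ if Shapiro's conjecture is true. That conjecture states that two coprime exponential sums have finitely many common zeros. It is open, and follows from Schanuel's conjecture [DMT].

To see these claims, divide the minors in Proposition 6 by their greatest common divisor in the factorial ring $\mathbb C[G]$. It suffices to show that the quotients have finitely many common zeros. The ideal they generate contains two coprime elements.

In rank at most one, these have no common zero. In rank two, they have finitely many common zeros in $(\mathbb C^*)^2$, and $s\mapsto(e^{a_1s},e^{a_2s})$ is injective for a basis $a_1,a_2$ of $G$. In general, they remain coprime in the ring of all exponential sums, since that ring is free over $\mathbb C[G]$. So Shapiro's conjecture applies.

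## 7. Comparison with smooth cohomology

**No preserved leaves.** Here $\mathcal H^n=\bar H^n(\mathcal F)$, and our trace equals the Hilbert space trace of [AK]. Indeed, the operator induced by $A_f$ on $L^2$ leafwise harmonic forms is smoothing [AK, AKL1]. Its generalized eigenvectors with nonzero eigenvalue are therefore smooth, and Lidskii's theorem applies. Thus Theorem D(b) removes the isometry and orbit-growth hypotheses of [AKM] on Deninger's original cohomology.

**Only attracting leaves.** Again $\mathcal H^n=\bar H^n(\mathcal F)$. If there are no anomalous orbits, (1) holds exactly as conjectured. In this case, however, every $\chi(L)$ vanishes. Proposition 6 for the flow and for its reverse shows that $(W,\partial W)$ and $W$ are generically acyclic. So $\partial W$ is generically acyclic too. Nonzero fixed-point terms therefore require a repelling leaf.

**Repelling leaves.** Here smooth cohomology can give the wrong spectral trace, even without anomalous orbits. On $(\mathbb R/2\pi\mathbb Z)^2$, take
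$$\mathcal F=\ker(\cos\theta\,d\theta+\sin\theta\,du),\qquad Z=\sin\theta\,(\cos\theta\,\partial_\theta+\sin\theta\,\partial_u).$$
Both preserved circles are repelling. Add a small leafwise field, supported near them and equal to $\varepsilon\sin u\,\partial_u$ on them. The flow is then nondegenerate. Its only closed orbits are the two attracting orbits $\theta=\pm\pi/2$. The right sides of (1) and (2) both equal $4\pi\sum_{k\ge1}\delta_{2\pi k}$.

For the reversed flow, $\mathcal H^\bullet=\bar H^\bullet(\mathcal F)$ and $\hat\zeta=(1-e^{-2\pi s})^2$. By Theorem D, the alternating multiplicity on $\bar H^\bullet(\mathcal F)$ is $-2$ at each point of $i\mathbb Z$ and zero elsewhere. So the spectral supertrace of the original flow on smooth cohomology is $-4\pi\sum_{k\ge1}\delta_{2\pi k}$, which has the opposite sign. By Theorem C, allowing singularities along the repelling leaves gives the correct value.

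## References

[AK] J. A. Álvarez López, Y. A. Kordyukov, *Distributional Betti numbers of transitive foliations of codimension one*, in Foliations: Geometry and Dynamics, World Scientific, 2002.

[AKL1] J. A. Álvarez López, Y. A. Kordyukov, E. Leichtnam, *Analysis on Riemannian foliations of bounded geometry*, Münster J. Math. 13 (2020).

[AKL2] —, *Simple foliated flows*, Tohoku Math. J. 74 (2022).

[AKL3] —, *A trace formula for foliated flows*, arXiv:2402.06671.

[AKM] J. A. Álvarez López, J. Kim, M. Morishita, *Regularized determinant formulas for the zeta functions of 3-dimensional Riemannian foliated dynamical systems*, arXiv:2410.20758.

[D1] C. Deninger, *Some analogies between number theory and dynamical systems on foliated spaces*, Doc. Math., Extra Vol. ICM I (1998), 163–186.

[D2] —, *Number theory and dynamical systems on foliated spaces*, arXiv:math/0204110.

[D3] —, *Analogies between analysis on foliated spaces and arithmetic geometry*, arXiv:0709.2801.

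[DMT] P. D'Aquino, A. Macintyre, G. Terzo, *From Schanuel's conjecture to Shapiro's conjecture*, Comment. Math. Helv. 89 (2014).

[DR] N. V. Dang, G. Rivière, *Topology of Pollicott–Ruelle resonant states*, arXiv:1703.08037.

[DS] C. Deninger, W. Singhof, *A counterexample to smooth leafwise Hodge decomposition for general foliations and to a type of dynamical trace formulas*, Ann. Inst. Fourier 51 (2001), 209–219.

[F] D. Fried, *Homological identities for closed orbits*, Invent. Math. 71 (1983).

[FS] F. Faure, J. Sjöstrand, *Upper bound on the density of Ruelle resonances for Anosov flows*, Comm. Math. Phys. 308 (2011).

[G] V. Guillemin, *Lectures on spectral theory of elliptic operators*, Duke Math. J. 44 (1977).

[K] J. Kim, *Leafwise cohomological expression of dynamical zeta functions on foliated dynamical systems*, arXiv:1912.02159.

[L] R. E. Langer, *On the zeros of exponential sums and integrals*, Bull. Amer. Math. Soc. 37 (1931).

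[MP] V. Muñoz, R. Pérez-Marco, *Poisson–Newton formulas and Dirichlet series*, arXiv:1301.6511.

[S] R. T. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. Amer. Math. Soc. 15 (1964).

[T] V. Turaev, *Introduction to Combinatorial Torsions*, Birkhäuser, 2001.
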